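\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage[colorlinks,citecolor=red]{hyperref}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\e{\mathrm{e}}
\def\d{\mathrm{d}}
\def\eps{\varepsilon}
\def\A{\mathrm{A}}
\def\M{\mathrm{M}}
\def\Po{\mathrm{P}}
\def\W{\mathcal{W}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\begin{document}

\title[Poisson averages along algebraic curves]{Directional maximal functions along algebraic curves via Poisson averages}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary: 42B25. Secondary: 14P05, 41A50}
\keywords{Directional maximal operators, algebraic curves, Poisson kernel, Tchebycheff systems}

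\begin{abstract}
We give a short proof of the theorem of Di Plinio and Parissis on maximal averages over segments with directions on a real algebraic curve, and we improve their estimate. For $N$ directions on a curve of degree $D$ in $\R^n$, the $L^2$ operator norm is at most $C_nD\log(2+N)$. The first ingredient is a factorization of directional Poisson averages. Together with Rolle's theorem, it gives a logarithmic bound on every Tchebycheff arc, whatever its shape. The second is a decomposition of the curve into $C_nD^2$ points and such arcs, obtained from B\'ezout's theorem. Combined with Chan's partition trees, the same factorization gives the sharp bound $N^{\frac{n-2}{2(n-1)}}$ for $N$ arbitrary directions in every dimension $n\geq3$.
\end{abstract}
\maketitle

\section{Introduction}
This paper concerns averages over segments of all lengths, pointing in finitely many directions taken from a curve. Given a finite set $V\subset\R^n$, write
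\[
\M_Vf(x)\coloneqq\sup_{\substack{v\in V\\ r>0}}\frac1{2r}\int_{-r}^r|f(x-tv)|\,\d t,\qquad x\in\R^n,
\]
and $\M_v\coloneqq\M_{\{v\}}$. Note that $\M_{\lambda v}=\M_v$ for $\lambda\neq0$, and that $\M_0f=|f|$. Di Plinio and Parissis \cite{DP} recently proved that, when $V$ lies on an algebraic curve, the $L^2$ norm of $\M_V$ grows polynomially in the degree and more slowly than any power of $\#V$. We prove a stronger estimate by an elementary argument.

\subsection{Principal result}
The theorem of \cite{DP} is stated for the smooth averages
\[
\widehat{\A_{v,r}f}(\xi)=\varphi(r\xi\cdot v)\widehat f(\xi),\qquad \A_Vf\coloneqq\sup_{v\in V,\,r>0}|\A_{v,r}f|,
\]
where $\varphi$ is a fixed function in $\mathcal C_c^\infty(\R)$. The rapid decay of the kernel gives $\A_Vf\leq C_\varphi\M_Vf$, so it is enough to estimate $\M_V$.

\begin{theorem}\label{thm:main}
Let $n\geq2$, and let $Z\subset\R^n$ be a real algebraic set of dimension at most one and degree at most $D\geq1$. Then
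\begin{equation}\label{eq:main}
\sup_{\substack{V\subset Z\\ \#V\leq N}}\|\M_V\|_{L^2(\R^n)\to L^2(\R^n)}\leq C_nD\log(2+N),\qquad N\geq1.
\end{equation}
The same holds for $\A_V$, with a constant depending also on $\varphi$.
\end{theorem}

Dimension and degree have the same meaning as in \cite{DP}, recalled in Section~\ref{sec:algebraic}. In particular, $Z$ may be reducible or singular and may have isolated points. Estimate \eqref{eq:main} implies the bound $C_{n,\eps}D^{C_n}N^\eps$ of \cite[Theorem 1]{DP}, with $1$ as the exponent of $D$. It also implies the refinement given there, in which $N^\eps$ is replaced by $\exp(c_n\sqrt{\log(\e+N)})$. The growth in $N$ is optimal already for equispaced directions on a circle; see \cite[Section 2]{DPsurvey}. We do not claim that the power of $D$ is optimal.

In the plane, the bound $\log N$ for arbitrary directions is due to Katz \cite{Katz}. It was reproved by Alfonseca, Soria and Vargas \cite{ASV} through an almost orthogonality principle. In higher dimensions, C\'ordoba \cite{Cordoba} treated tubes of fixed eccentricity along curves that meet each hyperplane boundedly many times. For such curves, Christ, Duoandikoetxea and Rubio de Francia \cite{CDR} proved a logarithmic bound for the maximal directional Hilbert transform, and anticipated the corresponding result for averages. Single-scale averages along algebraic varieties were studied in \cite{DPAJM}. To our knowledge, \cite{DP} contains the only previous proof of a subpower bound at all scales for arbitrary finite subsets of a general algebraic curve. None of its results is used below.

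\subsection{An application}
The analytic part of the proof also applies to directions with no structure.

\begin{corollary}\label{cor:arbitrary}
For every $n\geq3$,
\[
\sup_{\substack{V\subset\R^n\\ \#V\leq N}}\|\M_V\|_{L^2(\R^n)\to L^2(\R^n)}\leq C_nN^{\frac{n-2}{2(n-1)}},\qquad N\geq1.
\]
\end{corollary}

This order of growth is attained by equidistributed directions, for which the upper bound is due to Kim \cite{Kim}. For $n=3$, the estimate was known up to a power of $\log N$, by Demeter \cite{Demeter} at a single scale and by \cite{DP} at all scales. The case $n\geq4$ is left open in \cite[Section 8]{DP}. The corollary relies on a theorem of Chan \cite{Chan}, which plays no part in the proof of Theorem~\ref{thm:main}.

\subsection{The mechanism of the proof}
The argument of \cite{DP} compares each direction with a nearby one, and must then control the overlap of thickened hyperplanes. This requires quantitative information on the shape of the curve, encoded in switch moduli and obtained from the cellular preparation of Binyamini and Novikov \cite{BN}.

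We work with the Poisson multiplier $\e^{-2\pi r|\xi\cdot v|}$, for which no thickening is needed. If $v=\sum_{j=1}^k\lambda_je_j$ with $\lambda_j\geq0$, and the numbers $\xi\cdot e_j$ all have the same sign, then
\begin{equation}\label{eq:factor}
\e^{-2\pi r|\xi\cdot v|}=\prod_{j=1}^k\e^{-2\pi r\lambda_j|\xi\cdot e_j|}.
\end{equation}
On these frequencies, the single operator $\M_{e_1}\cdots\M_{e_k}$ controls all scales and all directions in the cone generated by the $e_j$.

For a piece of a Tchebycheff arc $\gamma$, an identity like \eqref{eq:factor} holds as soon as $\xi\cdot\gamma$ and its successive weighted derivatives have no zeros on that piece. By Rolle's theorem, a generic $\xi$ fails this test on only boundedly many disjoint pieces. We bisect the directions $\log_2N$ times and apply Plancherel's theorem in each generation. The resulting bound does not depend on the shape of the arc. It therefore suffices to cut an algebraic curve at the zeros of one polynomial of degree $O_n(D)$.

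The individual tools are classical. Identity \eqref{eq:factor} underlies the maximal theorem for Hardy spaces on the tube over an octant \cite[Chapter III]{SW}. Domination by a strong maximal function away from a bad set of frequencies goes back to Nagel, Stein and Wainger \cite{NSW}; see also \cite{PR}. The bisection is the Rademacher--Menshov argument, used for directional operators in \cite{CDR}. The expansion in Lemma~\ref{lem:expansion} is a weighted form of Abel--Goncharov interpolation, as it appears in Bernstein's theory of regularly monotone functions \cite{Boas}. The reduction of a system of functions by alternate division and differentiation is found in \cite{Polya,KS}, and the idea of passing through Tchebycheff systems in this problem is taken from \cite{DP}.

\subsubsection*{Structure of the paper}
Section~\ref{sec:AO} contains the Fourier analysis. Section~\ref{sec:arcs} proves the maximal estimate for Tchebycheff arcs, and Section~\ref{sec:algebraic} decomposes algebraic curves and completes the proof of Theorem~\ref{thm:main}. Corollary~\ref{cor:arbitrary} is proved in Section~\ref{sec:application}.

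\section{An almost orthogonality principle for Poisson averages}\label{sec:AO}
We first bound the maximal operator on frequencies where its multiplier factors, and then sum such bounds over a tree of blocks of directions.

\subsection{Poisson averages}
Let $c_0\geq1$ be the norm of the centered Hardy--Littlewood maximal operator on $L^2(\R)$. By Fubini's theorem, $\|\M_v\|_{2\to2}\leq c_0$ for every $v\in\R^n$. For $r\geq0$ and $f\in L^2(\R^n)$, define
\[
\Po_{v,r}f(x)\coloneqq\frac1\pi\int_\R f(x-rtv)\frac{\d t}{1+t^2},\qquad \Po_Vf\coloneqq\sup_{v\in V,\,r\in2^{\Z}}|\Po_{v,r}f|.
\]
The Fourier multiplier of $\Po_{v,r}$ is $\e^{-2\pi r|\xi\cdot v|}$. Almost everywhere,
\begin{equation}\label{eq:comparison}
|\Po_{v,r}f|\leq\M_vf,\qquad \M_Vf\leq2\pi\,\Po_V|f|.
\end{equation}
The first inequality holds because the Poisson kernel is an average of normalized indicators of symmetric intervals; for $r=0$ it follows from Lebesgue's differentiation theorem. For the second, round the length of the segment up to a power of two, and use $1\leq2/(1+t^2)$ on $[-1,1]$.

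For a measurable set $\Omega\subset\R^n$, let $L^2_\Omega$ be the space of $g\in L^2(\R^n)$ such that $\widehat g$ vanishes outside $\Omega$.

\begin{lemma}\label{lem:factor}
Let $W\subset\R^n$ be finite, $\Omega\subset\R^n$ measurable, and $e_1,\ldots,e_k\in\R^n$. Suppose that for each $v\in W$ there are $\lambda_1(v),\ldots,\lambda_k(v)\geq0$ such that
\begin{equation}\label{eq:additive}
|\xi\cdot v|=\sum_{j=1}^k\lambda_j(v)|\xi\cdot e_j|,\qquad \xi\in\Omega.
\end{equation}
Then $\|\Po_Wg\|_2\leq c_0^k\|g\|_2$ for every $g\in L^2_\Omega$.
\end{lemma}

\begin{proof}
Fix $v\in W$ and $r\in2^\Z$. Comparing multipliers on $\Omega$, and then using \eqref{eq:comparison}, we get
\[
|\Po_{v,r}g|=\left|\Po_{e_1,r\lambda_1(v)}\cdots\Po_{e_k,r\lambda_k(v)}g\right|\leq\M_{e_1}\cdots\M_{e_k}g
\]
almost everywhere. The right-hand side does not depend on the countably many pairs $(v,r)$, and its norm is at most $c_0^k\|g\|_2$.
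\end{proof}

\subsection{Summation over a tree}
A \emph{tree with branching $b$} on a finite set $V$ is a sequence $\W_0,\ldots,\W_m$ of partitions of $V$ in which each block of $\W_\ell$ is a union of at most $b$ blocks of $\W_{\ell+1}$, and $\W_m$ consists of singletons. Blocks of different generations $\ell$ are regarded as distinct. The \emph{ancestors} of a block are the blocks of earlier generations that contain it.

\begin{proposition}\label{prop:tree}
Let $\W_0,\ldots,\W_m$ be a tree with branching $b$ on $V\subset\R^n$, and let $B\geq c_0$. Suppose that each block $W\in\W_\ell$, $\ell<m$, is assigned a measurable set $\Omega_W\subset\R^n$, in such a way that
\begin{enumerate}
\item[(i)] $\|\Po_Wg\|_2\leq B\|g\|_2$ for every $g\in L^2_{\Omega_W}$;
\item[(ii)] for almost every $\xi$, at most $\kappa_\ell$ blocks $W\in\W_\ell$ have $\xi\notin\Omega_W$.
\end{enumerate}
Then
\[
\|\M_V\|_{2\to2}\leq2\pi B\Big((\#\W_0)^{\frac12}+\sum_{\ell=0}^{m-1}(b\kappa_\ell)^{\frac12}\Big).
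\]
\end{proposition}

\begin{proof}
For the singletons $W\in\W_m$, put $\Omega_W\coloneqq\R^n$; then (i) holds for them too. Given $f\in L^2(\R^n)$ and a block $W$, let $f_W$ be the Fourier restriction of $f$ to
\[
\Gamma_W\coloneqq\Omega_W\setminus\bigcup\{\Omega_{W'}: W'\text{ is an ancestor of }W\}.
\]
Each $v\in V$ lies in one block $W$ of each generation, and the corresponding $m+1$ sets $\Gamma_W$ partition $\R^n$. Hence $f=\sum_{W\ni v}f_W$ for every $v\in V$, and so
\[
\Po_Vf\leq\sum_{\ell=0}^m\Big(\sum_{W\in\W_\ell}(\Po_Wf_W)^2\Big)^{\frac12}.
\]
By (i),
\[
\|\Po_Vf\|_2\leq B\sum_{\ell=0}^m\Big(\sum_{W\in\W_\ell}\|f_W\|_2^2\Big)^{\frac12}.
\]
For $\ell=0$, the inner sum is at most $\#\W_0\|f\|_2^2$. If $\ell\geq1$ and $\xi\in\Gamma_W$ with $W\in\W_\ell$, then $\xi\notin\Omega_{W'}$ for the ancestor $W'\in\W_{\ell-1}$. By (ii), almost every $\xi$ therefore lies in at most $b\kappa_{\ell-1}$ of these sets $\Gamma_W$. Plancherel's theorem then bounds the inner sum by $b\kappa_{\ell-1}\|f\|_2^2$. Apply the resulting estimate to $|f|$ and use \eqref{eq:comparison}.
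\end{proof}

\section{Tchebycheff arcs and the maximal theorem}\label{sec:arcs}
We now verify the two hypotheses of Proposition~\ref{prop:tree} for curves that become constant after finitely many weighted differentiations.

\begin{definition}\label{def:arc}
Let $J$ be an interval. A curve $\gamma:J\to\R^n$ is a \emph{Tchebycheff arc of order $k$} if there are continuous curves $\gamma_1=\gamma,\gamma_2,\ldots,\gamma_k$ on $J$, with $\gamma_k$ a nonzero constant, such that
\begin{equation}\label{eq:chain}
\gamma_j(t)-\gamma_j(s)=\int_s^tw_j\gamma_{j+1},\qquad s,t\in J,\quad 1\leq j<k,
\end{equation}
where each weight $w_j$ is locally integrable, and is either positive almost everywhere or negative almost everywhere.
\end{definition}

\begin{theorem}\label{thm:arc}
There is an absolute constant $C$ such that, for every Tchebycheff arc $\gamma:J\to\R^n$ of order $k$ and every $V\subset\gamma(J)$ with $\#V\leq N$,
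\[
\|\M_V\|_{2\to2}\leq C^k\log(2+N).
\]
\end{theorem}

Every canonical curve in the sense of \cite[Section 3]{DP} is a Tchebycheff arc. For these curves, Theorem~\ref{thm:arc} thus removes the hypotheses on switch moduli and on doubling imposed in \cite[Sections 4 and 7]{DP}.

\subsection{Zero counting and the endpoint expansion}
Fix the arc. For $\xi\in\R^n$ write $h_j\coloneqq\xi\cdot\gamma_j$, and for a compact interval $I\subset J$ define the open set
\[
\Omega_I\coloneqq\{\xi\in\R^n:\ \text{none of }h_1,\ldots,h_k\text{ has a zero in }I\}.
\]

\begin{lemma}\label{lem:rolle}
If $\xi\cdot\gamma_k\neq0$, then in any family of pairwise disjoint compact intervals $I\subset J$, at most $k(k-1)/2$ satisfy $\xi\notin\Omega_I$.
\end{lemma}

\begin{proof}
By \eqref{eq:chain}, there is a zero of $h_{j+1}$ strictly between any two zeros of $h_j$. Since $h_k$ has no zeros, $h_j$ has at most $k-j$. Sum over $j$.
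\end{proof}

\begin{lemma}\label{lem:expansion}
Let $I=[a,b]\subset J$ and let $W\subset\gamma(I)$ be finite. Then
\[
\|\Po_Wg\|_2\leq(2c_0)^k\|g\|_2,\qquad g\in L^2_{\Omega_I}.
\]
\end{lemma}

\begin{proof}
Let $\xi\in\Omega_I$. For $j<k$, each of $h_j$ and $w_jh_{j+1}$ has a fixed sign almost everywhere on $I$, so $|h_j|$ is monotone there; and $|h_k|$ is constant. Hence $\Omega_I$ is the union, over $c=(c_1,\ldots,c_k)\in\{a,b\}^k$, of the measurable sets
\[
\Omega_{I,c}\coloneqq\Big\{\xi\in\Omega_I:\ |h_j(c_j)|=\min_I|h_j|\ \text{ for }1\leq j\leq k\Big\}.
\]
Fix $c$. For $j<k$, let $L_ju(t)$ be the integral of $|w_j|u$ over the unoriented interval between $c_j$ and $t$. The operators $L_j$ are positive and do not depend on $\xi$. For $\xi\in\Omega_{I,c}$, the function $|h_j|$ grows as one moves away from $c_j$, so \eqref{eq:chain} gives
\[
|h_j|=|h_j(c_j)|+L_j|h_{j+1}|\quad\text{on }I,\qquad 1\leq j<k.
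\]
Substituting these identities into one another, and using $|h_k|=|h_k(c_k)|$, we obtain
\[
|\xi\cdot\gamma(t)|=\sum_{j=1}^k(L_1\cdots L_{j-1}\mathbf 1)(t)\,|\xi\cdot\gamma_j(c_j)|,\qquad t\in I,\quad \xi\in\Omega_{I,c},
\]
where the coefficient for $j=1$ is $1$. This is \eqref{eq:additive} with $e_j=\gamma_j(c_j)$. Split $g$ into at most $2^k$ Fourier restrictions to disjoint subsets of the sets $\Omega_{I,c}$, and apply Lemma~\ref{lem:factor} to each.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:arc}}
For each $v\in V$ choose $t_v\in J$ with $\gamma(t_v)=v$, and order $V$ according to $t_v$. Let $m\coloneqq\lceil\log_2N\rceil$. For $0\leq\ell\leq m$, let $\W_\ell$ be the partition of $V$ into consecutive groups of $2^{m-\ell}$ vectors, the last group possibly being smaller. This is a tree with branching $2$ and $\#\W_0=1$.

To a block $W$ assign the set $\Omega_I$, where $I$ is the smallest interval containing $\{t_v:v\in W\}$. Within each generation these intervals are disjoint. Lemmas~\ref{lem:expansion} and~\ref{lem:rolle} give the hypotheses of Proposition~\ref{prop:tree}, with $B=(2c_0)^k$ and $\kappa_\ell=k(k-1)/2$. Therefore
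\[
\|\M_V\|_{2\to2}\leq2\pi(2c_0)^k(1+km)\leq C^k\log(2+N),
\]
as claimed. \qed

\section{Algebraic curves and Tchebycheff arcs}\label{sec:algebraic}
It remains to reduce an algebraic curve to the arcs of Section~\ref{sec:arcs}.

\medskip\noindent\emph{Conventions.} The dimension and degree of a real algebraic set $Z\subset\R^n$ are those of its Zariski closure $Z^\C\subset\C^n$. The degree of an irreducible set is that of its projective closure, a point having degree one, and the degree of $Z^\C$ is the sum of the degrees of its irreducible components. Constants $C_n$ depend only on $n$. We use two standard facts about an irreducible curve $Y\subset\C^n$ of degree $\delta$.
\begin{enumerate}
\item[(A)] A polynomial of degree at most $s$ either vanishes identically on $Y$ or has at most $s\delta$ zeros on $Y$. This is B\'ezout's theorem \cite[Theorem I.7.7]{Hartshorne}.
\item[(B)] $Y$ has no isolated points in the Euclidean topology; indeed it is infinite and connected \cite[Chapter 7]{Shafarevich}.
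\end{enumerate}
In particular, if a product of polynomials vanishes identically on $Y$, then so does one of the factors.

\subsection{Statement of the decomposition}
The geometric input for Theorem~\ref{thm:main} is the following.

\begin{proposition}\label{prop:decomposition}
A real algebraic set $Z\subset\R^n$ of dimension at most one and degree at most $D$ is covered by at most $C_nD^2$ sets, each of which is a point or consists of nonzero multiples of points of one Tchebycheff arc of order at most $n$.
\end{proposition}

\subsection{Differentiation along the curve}
The next lemma expresses differentiation along a curve by a polynomial vector field of controlled degree.

\begin{lemma}\label{lem:field}
Let $Y\subset\C^n$ be an irreducible curve of degree $\delta$ with infinitely many real points, on which the coordinate $x_1$ is not constant. There are a real polynomial $q$, not identically zero on $Y$, and a vector field $X$ with real polynomial coefficients, all of degree at most $2n\delta$, with the following property. Near each $y\in Y$ with $q(y)\neq0$, the curve $Y$ is a holomorphic graph $\eta(z)=(z,\eta_2(z),\ldots,\eta_n(z))$, and
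\begin{equation}\label{eq:derivative}
(g\circ\eta)'=\frac{Xg}{q}\circ\eta\qquad\text{for every polynomial }g.
\end{equation}
If $y$ is real, then $\eta(z)$ is real for real $z$.
\end{lemma}

\begin{proof}
Fix $2\leq i\leq n$. The real polynomials in $x_1,x_i$ of degree at most $2\delta$ form a space of dimension $(2\delta+1)(\delta+1)>2\delta^2+1$. Hence a nonzero one vanishes at $2\delta^2+1$ real points of $Y$, and so on all of $Y$ by (A). Let $p_i$ have least degree among the nonzero real polynomials in $x_1,x_i$ that vanish on $Y$. It involves $x_i$, since otherwise $x_1$ would take finitely many values on $Y$ and would be constant by (A). By minimality, $\partial_ip_i$ does not vanish identically on $Y$. Set
\[
q\coloneqq\prod_{i=2}^n\partial_ip_i,\qquad X\coloneqq q\,\partial_1-\sum_{i=2}^n\frac{q}{\partial_ip_i}(\partial_1p_i)\,\partial_i.
\]

Let $y\in Y$ with $q(y)\neq0$. By the implicit function theorem, near $y$ the set $\{p_2=\cdots=p_n=0\}$, which contains $Y$, is a holomorphic graph $\eta$ over a disc centered at $y_1$. It is real on the real axis when $y$ is real. Moreover $\eta_i'=-(\partial_1p_i/\partial_ip_i)\circ\eta$, which gives \eqref{eq:derivative}. By (B), we have $\eta(z)\in Y$ along a sequence of points $z\neq y_1$ tending to $y_1$. The identity theorem, applied to the equations of $Y$, shows that the whole graph lies in $Y$.
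\end{proof}

\subsection{Proofs of the decomposition and of the maximal estimate}

\begin{proof}[Proof of Proposition~\ref{prop:decomposition}]
The irreducible components of $Z^\C$ are points and curves, whose degrees sum to at most $D$. Each of the curves has infinitely many real points, since otherwise it could be replaced by a finite set, contradicting the minimality of $Z^\C$. It therefore suffices to cover $Y\cap\R^n$ by $C_n\delta^2$ sets of the required kind, where $Y$ is an irreducible curve of degree $\delta$ with infinitely many real points. After permuting coordinates, $x_1$ is not constant on $Y$. Let $q$ and $X$ be given by Lemma~\ref{lem:field}.

\smallskip\noindent\emph{The cutting polynomial.} We define real polynomial maps $G_j:\C^n\to\C^n$, starting from $G_1(x)\coloneqq x$. As long as $G_j$ is not identically zero on $Y$, choose a coordinate $u_j$ of $G_j$ that is not identically zero on $Y$, and put
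\[
G_{j+1}\coloneqq u_j\,XG_j-(Xu_j)\,G_j.
\]
The chosen coordinate becomes zero in $G_{j+1}$. A coordinate $g$ of $G_j$ that already vanishes on $Y$ still does so in $G_{j+1}$, because $Xg$ vanishes on $Y\setminus\{q=0\}$ by \eqref{eq:derivative}, and hence on $Y$ by (A). Thus the process stops with $G_{k+1}=0$ on $Y$, for some $1\leq k\leq n$. Since $\deg G_{j+1}\leq2\deg G_j+2n\delta$, the polynomial
\[
Q\coloneqq q\,u_1\cdots u_k
\]
has degree at most $C_n\delta$. It is not identically zero on $Y$, so it has at most $C_n\delta^2$ zeros there. The real ones are the points of our cover.

\smallskip\noindent\emph{The arcs.} By Lemma~\ref{lem:field}, the set $S\coloneqq(Y\cap\R^n)\setminus\{Q=0\}$ is an analytic one-dimensional manifold on which $x_1$ is a local coordinate. A connected component $\Gamma$ of $S$ cannot be a circle, as $x_1$ has no local maximum. Hence $x_1$ is strictly monotone along $\Gamma$, and $\Gamma$ is a graph $\eta:J\to\R^n$ over an open interval $J$. Put
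\[
\gamma_j\coloneqq\frac{G_j}{u_j}\circ\eta\quad(1\leq j\leq k),\qquad w_j\coloneqq\frac{u_{j+1}}{q\,u_j^2}\circ\eta\quad(1\leq j<k).
\]
The weights $w_j$ are continuous and have no zeros. By \eqref{eq:derivative} and the quotient rule,
\[
\gamma_j'=\frac{G_{j+1}}{q\,u_j^2}\circ\eta.
\]
This equals $w_j\gamma_{j+1}$ for $j<k$, and $0$ for $j=k$. The constant $\gamma_k$ is nonzero, since one of its coordinates is $1$. Thus $\gamma_1$ is a Tchebycheff arc of order $k$. Each point $\eta(t)=u_1(\eta(t))\gamma_1(t)$ of $\Gamma$ is a nonzero multiple of a point of this arc.

\smallskip\noindent\emph{The number of arcs.} We use the familiar device of intersecting with a level set of a proper function. The function $F\coloneqq x_1^2+\cdots+x_n^2+Q^{-2}$ has compact sublevel sets in $S$. Each component of $S$ is closed in $S$ and noncompact, so $F$ is unbounded on it. Given any $K$ components, each of them therefore meets $\{F=R\}$ for all large $R$. This produces $K$ zeros on $Y$ of
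\[
(x_1^2+\cdots+x_n^2-R)\,Q^2+1.
\]
Since $Q$ is not identically zero on $Y$, this polynomial vanishes identically on $Y$ for at most one value of $R$. By (A), we get $K\leq\delta(2\deg Q+2)\leq C_n\delta^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $V\subset Z$ with $\#V\leq N$. The cover of Proposition~\ref{prop:decomposition} splits $V$ into at most $C_nD^2$ sets $V_i$. A single point contributes an operator of norm at most $c_0$. For the other sets, rescaling the vectors does not change $\M_{V_i}$, so Theorem~\ref{thm:arc} applies. Since $(\M_Vf)^2\leq\sum_i(\M_{V_i}f)^2$,
\[
\|\M_V\|_{2\to2}\leq\Big(\sum_i\|\M_{V_i}\|_{2\to2}^2\Big)^{\frac12}\leq C_nD\log(2+N).
\]
The estimate for $\A_V$ follows from $\A_Vf\leq C_\varphi\M_Vf$.
\end{proof}

\section{An application to arbitrary directions}\label{sec:application}
For general sets of directions, the tree in Proposition~\ref{prop:tree} is supplied by Chan's hierarchical version \cite{Chan} of Matou\v sek's partition theorem \cite{Matousek}. We quote it in the form of \cite[Theorem 3.4]{CZ}, with consecutive powers of two as parameters. A hyperplane \emph{crosses} a set if the set has points strictly on both sides of it.

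\begin{theorem}[Chan]\label{thm:chan}
Let $d\geq2$, and let $E\subset\R^d$ consist of $N=2^m$ points in general position, with $N$ sufficiently large in terms of $d$. Put $m_0\coloneqq\lfloor m(1-1/d)\rfloor$. There are a tree $\W_{m_0},\ldots,\W_m$ on $E$ with branching $C_d$, and a simplex $\Delta_W\supset W$ for each block $W$, such that for $m_0\leq\ell\leq m$:
\begin{enumerate}
\item[(i)] $\#\W_\ell\leq C_d2^\ell$;
\item[(ii)] every affine hyperplane crosses at most $C_d2^{\ell(1-1/d)}$ of the simplices $\Delta_W$, $W\in\W_\ell$.
\end{enumerate}
\end{theorem}

The simplices in this theory may be unbounded. After taking closures and intersecting with a cube containing $E$, each $\Delta_W$ is a convex polytope with at most $C_d$ vertices, and (ii) still holds.

\begin{proof}[Proof of Corollary~\ref{cor:arbitrary}]
Let $d\coloneqq n-1$. By adding vectors we may assume that $\#V=N=2^m$ is large. Fatou's lemma, applied with continuous compactly supported $f$, shows that $\|\M_V\|_{2\to2}$ is lower semicontinuous in the vectors of $V$. After perturbing and rescaling them, we may therefore assume that $V$ is a set of $N$ points in general position in the affine hyperplane $\{x_n=1\}\simeq\R^d$.

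Apply Theorem~\ref{thm:chan} to $V$. For a block $W$, let $e_1,\ldots,e_k\in\{x_n=1\}$ be the vertices of $\Delta_W$. Let $\Omega_W$ be the set of $\xi$ for which the numbers $\xi\cdot e_j$ are all nonnegative or all nonpositive. Each $v\in W$ is a convex combination of the $e_j$, so \eqref{eq:additive} holds on $\Omega_W$. By Lemma~\ref{lem:factor}, hypothesis (i) of Proposition~\ref{prop:tree} holds with $B=C_n$. If $\xi\notin\Omega_W$, then $\xi^\perp\cap\{x_n=1\}$ crosses $\Delta_W$, so hypothesis (ii) holds with $\kappa_\ell=C_n2^{\ell(1-1/d)}$. Consequently,
\[
\|\M_V\|_{2\to2}\leq C_n\Big(2^{\frac{m_0}2}+\sum_{\ell=m_0}^{m-1}2^{\frac\ell2(1-\frac1d)}\Big)\leq C_nN^{\frac12(1-\frac1d)}=C_nN^{\frac{n-2}{2(n-1)}}.\qedhere
\]
\end{proof}

\begin{thebibliography}{99}

\bibitem{ASV} A. Alfonseca, F. Soria and A. Vargas, \emph{An almost-orthogonality principle in $L^2$ for directional maximal functions}, Contemp. Math. \textbf{320} (2003), 1--7.

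\bibitem{BN} G. Binyamini and D. Novikov, \emph{Complex cellular structures}, Ann. of Math. (2) \textbf{190} (2019), 145--248.

\bibitem{Boas} R. P. Boas, \emph{Signs of derivatives and analytic behavior}, Amer. Math. Monthly \textbf{78} (1971), 1085--1093.

\bibitem{Chan} T. M. Chan, \emph{Optimal partition trees}, Discrete Comput. Geom. \textbf{47} (2012), 661--690.

\bibitem{CZ} T. M. Chan and D. W. Zheng, \emph{Simplex range searching revisited: how to shave logs in multi-level data structures}, Proc. ACM--SIAM Symposium on Discrete Algorithms, 2023; arXiv:2210.10172.

\bibitem{CDR} M. Christ, J. Duoandikoetxea and J. L. Rubio de Francia, \emph{Maximal operators related to the Radon transform and the Calder\'on--Zygmund method of rotations}, Duke Math. J. \textbf{53} (1986), 189--209.

\bibitem{Cordoba} A. C\'ordoba, \emph{Geometric Fourier analysis}, Ann. Inst. Fourier (Grenoble) \textbf{32} (1982), no. 3, 215--226.

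\bibitem{Demeter} C. Demeter, \emph{$L^2$ bounds for a Kakeya-type maximal operator in $\R^3$}, Bull. Lond. Math. Soc. \textbf{44} (2012), 716--728.

\bibitem{DPAJM} F. Di Plinio and I. Parissis, \emph{Maximal directional operators along algebraic varieties}, Amer. J. Math. \textbf{143} (2021), 1463--1503.

\bibitem{DPsurvey} F. Di Plinio and I. Parissis, \emph{Maximal directional singular integrals}, arXiv:2610.02483.

\bibitem{DP} F. Di Plinio and I. Parissis, \emph{Directional maximal functions along algebraic curves}, arXiv:2611.15517.

\bibitem{Hartshorne} R. Hartshorne, \emph{Algebraic geometry}, Springer, 1977.

\bibitem{KS} S. Karlin and W. J. Studden, \emph{Tchebycheff systems: with applications in analysis and statistics}, Interscience, 1966.

\bibitem{Katz} N. H. Katz, \emph{Maximal operators over arbitrary sets of directions}, Duke Math. J. \textbf{97} (1999), 67--79.

\bibitem{Kim} J. Kim, \emph{Almost-orthogonality principles for certain directional maximal functions}, J. Geom. Anal. \textbf{31} (2021); arXiv:2004.00141.

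\bibitem{Matousek} J. Matou\v sek, \emph{Efficient partition trees}, Discrete Comput. Geom. \textbf{8} (1992), 315--334.

\bibitem{NSW} A. Nagel, E. M. Stein and S. Wainger, \emph{Differentiation in lacunary directions}, Proc. Nat. Acad. Sci. U.S.A. \textbf{75} (1978), 1060--1062.

\bibitem{PR} J. Parcet and K. M. Rogers, \emph{Directional maximal operators and lacunarity in higher dimensions}, Amer. J. Math. \textbf{137} (2015), 1535--1557.

\bibitem{Polya} G. P\'olya, \emph{On the mean-value theorem corresponding to a given linear homogeneous differential equation}, Trans. Amer. Math. Soc. \textbf{24} (1922), 312--324.

\bibitem{Shafarevich} I. R. Shafarevich, \emph{Basic algebraic geometry 2}, third ed., Springer, 2013.

\bibitem{SW} E. M. Stein and G. Weiss, \emph{Introduction to Fourier analysis on Euclidean spaces}, Princeton University Press, 1971.

\end{thebibliography}

\end{document}
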